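\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black,urlcolor=black]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{techlem}[thm]{Technical Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\renewcommand{\thesubsection}{\arabic{subsection}}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[On fundamental groups in positive Ricci curvature]{On fundamental groups\\ in positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every finite nilpotent group which has a central series with $n-3$ cyclic factors is the fundamental group of a closed $n$-manifold of positive Ricci curvature.
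By a theorem of Kapovitch and Wilking, the fundamental group of any such manifold has a subgroup of bounded index with a central series of $n$ cyclic factors.

As a consequence, we determine the families of groups that occur, in bounded dimension, as fundamental groups of closed manifolds with positive, nonnegative, or almost nonnegative Ricci curvature.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection{}
The \emph{length} of a finitely generated nilpotent group $N$ is the least $s$ for which there is a chain of normal subgroups
\[1=N_0\subset N_1\subset\dots\subset N_s=N\]
such that each $N_i/N_{i-1}$ is cyclic and central in $N/N_{i-1}$.
The length does not increase under passing to subgroups or quotients.
For a prime $p$, every group of order $p^s$ has length at most $s$.

The following theorem answers Problem~\ref{problem} below.

\begin{thm}\label{thm:main}
Let $n\ge4$.
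Every finite nilpotent group of length at most $n-3$ is the fundamental group of a closed $n$-dimensional Riemannian manifold with positive Ricci curvature.
\end{thm}

Here $n-3$ cannot be replaced by $n+1$; see Theorem~\ref{thm:KW}.
We do not know the optimal additive constant.

\section*{Motivation}

\subsection{The problem}
Every finite group acts freely on some $\mathrm{SU}(k)$, and therefore it is the fundamental group of a manifold with $\Ric>0$.
Restrictions appear once the dimension is fixed.
Recall that a closed manifold has \emph{almost nonnegative Ricci curvature} if it carries metrics with $\Ric\ge-1$ and arbitrarily small diameter.
The next statement is contained in \cite[Theorem 1]{KW}.

\begin{thm}[Kapovitch--Wilking]\label{thm:KW}
The fundamental group of a closed $n$-manifold with almost nonnegative Ricci curvature has a nilpotent subgroup of index at most $C(n)$ and length at most $n$.
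\end{thm}

Under sectional curvature bounds much more is expected.
Conjecturally, the subgroup can be chosen abelian if the curvature is nonnegative \cite{FY}, and with central torsion if it is almost nonnegative \cite{KPT}.
Bru\`e, Naber and Semola \cite{BNS} showed that the analogous statements for Ricci curvature are false.
They found $9$-manifolds with $\Ric>0$ whose fundamental groups are, up to an extension of degree two, the Heisenberg groups over $\ZZ_k$.

Heisenberg groups have nilpotency class $2$.
As far as we know, it remained possible that for $\Ric>0$ the subgroup in Theorem~\ref{thm:KW} can always be chosen of class at most $2$.
This leaves the following problem.

\begin{problem}\label{problem}
Does positive Ricci curvature restrict the nilpotent subgroup in Theorem~\ref{thm:KW} by anything other than a bound on its length?
In particular, can its class be bounded independently of $n$?
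\end{problem}

By Theorem~\ref{thm:main}, both answers are negative.
We begin with the class.

\begin{cor}\label{cor:class}
For $n\ge6$, let $c(n)$ be the least number such that the fundamental groups of closed $n$-manifolds with $\Ric>0$ have nilpotent subgroups of class at most $c(n)$ and of uniformly bounded index.
Then
\[n-4\le c(n)\le n-1.\]
\end{cor}

Indeed, a group of length at most $n$ has class at most $n-1$.
For the lower bound, take a prime $p\ge n$ and form the group $\bigl(\ZZ_p[t]/(t^{n-4})\bigr)\rtimes\ZZ_p$, where a generator acts by multiplication by $1+t$.
It has order $p^{n-3}$ and class $n-4$, and its proper subgroups have index at least $p$.
In particular, Heisenberg groups occur already in dimension $6$.

\begin{cor}\label{cor:family}
For a family $\mathcal F$ of finitely generated groups the following are equivalent.
\begin{enumerate}
\item[(a)] For some $n$, every group in $\mathcal F$ is the fundamental group of a closed $n$-manifold with almost nonnegative Ricci curvature.
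\item[(b)] For some $C$ and $s$, every group in $\mathcal F$ has a nilpotent subgroup of index at most $C$ and length at most $s$.
\end{enumerate}
If these conditions hold, then $n$ and the manifolds in \textup{(a)} can be chosen so that $\Ric\ge0$ for the virtually abelian groups in $\mathcal F$, and $\Ric>0$ for the finite ones.
\end{cor}

Theorem~\ref{thm:KW} gives (a)$\Rightarrow$(b).
The converse follows from Theorem~\ref{thm:main} by familiar product constructions; compare \cite{W}.
We may assume $s\ge1$.

Let $\Gamma$ satisfy (b), and suppose first that it is finite.
Then it has a normal nilpotent subgroup $N$ of index $j\le C!$ and length at most $s$.
By Theorem~\ref{thm:main}, $N$ acts freely and isometrically on a closed simply connected manifold $X^{s+3}$ with $\Ric>0$.
The group $\Gamma$ acts isometrically on the space $X^j$ of $N$-equivariant maps $\Gamma\to X$, and $N$ acts there freely.
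Embed $\Gamma/N$ in $\mathrm{SU}(j+1)$.
Then $\Gamma$ acts freely and isometrically on the simply connected manifold $Y=X^j\times\mathrm{SU}(j+1)$, which has $\Ric>0$.

In general, choose a torsion-free normal subgroup $\Gamma_0\subset\Gamma$ of finite index, and construct $Y$ for $\Gamma/\Gamma_0$.
The group $\Gamma$ acts properly and cocompactly on a simply connected nilpotent Lie group $\mathcal N$ through a homomorphism $\Gamma\to\mathcal N\rtimes\Phi$, where $\Phi$ is a finite group of automorphisms \cite[Chapter 3]{D}.
The dimension of $\mathcal N$ is the Hirsch length of $\Gamma$, so it is at most $s$.
The diagonal action on $\mathcal N\times Y$ is free.
Choose a $\Phi$-invariant inner product on the Lie algebra, split the lower central series orthogonally, and multiply lengths in the $i$-th summand by $\eps^{3^i}$.
As $\eps\to0$, the curvature of $\mathcal N$ and the diameter of $\mathcal N/\Gamma$ tend to zero.
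Shrinking $Y$ as well, we see that $(\mathcal N\times Y)/\Gamma$ has almost nonnegative Ricci curvature.
If $\Gamma$ is virtually abelian, then $\mathcal N$ is flat.
All dimensions are bounded in terms of $C$ and $s$, and products with spheres make them equal.

\subsection{About the construction}
Our construction can be compared with the argument of Kapovitch, Petrunin and Tuschmann \cite{KPT} for towers of fiber bundles.
Two commuting loops in the base of a circle bundle span a torus, and the commutator of their lifts is given by the Euler number of the bundle over this torus.
The authors of \cite{KPT} carry through the tower a property which they call \emph{reliability}: if one of the loops has finite order, then the torus can be chosen so that a finite cover of it bounds a solid torus.
This forces the Euler number to vanish, and the torsion stays central.

We carry the opposite property through a tower of circle bundles.
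Before adding a floor, we remove a submanifold of codimension $3$ from the base.
This does not change the fundamental group, but it punctures the solid tori.
Afterwards every central extension by a finite cyclic group is realized by a circle bundle.

To keep the Ricci curvature positive we use one auxiliary circle, the same for all floors.
It is capped off only at the very end.
The removal of \emph{points} in the presence of a small auxiliary sphere or circle goes back to Sha and Yang \cite{SY} and to Anderson \cite{A}, who used the Schwarzschild metric, as we do.
The examples in \cite{BNS} likewise start from a circle fibration that degenerates over finitely many points of $\Sp^3$.
Surgery for weighted Ricci curvature is studied in \cite{RT}.
Our main tool, Technical Lemma~\ref{techlem}, removes an arbitrary framed submanifold of codimension $3$.
It makes no assumption on the geometry of the submanifold, and it can be applied repeatedly without raising the dimension.

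The construction gives no control of sectional curvature.

\section*{Proof of the theorem}

\subsection{Technical tools}
We denote by $d\theta^2$ and $d\sigma^2$ the standard metrics on $\Sp^1$ and $\Sp^2$, and by $\DD$ the closed unit disc.
The Laplacian is the trace of the Hessian.
Second fundamental forms of boundaries are taken with the sign that makes Euclidean balls convex, and $\nu$ is the outward unit normal.

\begin{defn}
A compact connected manifold $W$ with nonempty boundary is \emph{admissible} if it has a metric $g$ and a smooth function $h>0$ such that
\begin{enumerate}
\item the metric $G=g+h^2d\theta^2$ on $W\times\Sp^1$ has positive Ricci curvature; that is,
\[\Ric_g-h^{-1}\nabla^2h>0\quad\text{and}\quad\Delta h<0;\]
\item the boundary of $(W,g)$ is strictly convex.
\end{enumerate}
\end{defn}

There is no boundary condition on $h$, and $h$ may be multiplied by any positive constant.
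The metrics of the form $g+h^2d\theta^2$ are exactly the $\mathrm O(2)$-invariant metrics on $W\times\Sp^1$.

\begin{lem}\label{lem:corners}
In the definition above it suffices that the boundary be weakly convex.
One may also allow two weakly convex faces that meet at a right angle; then $W$ with its corner rounded is admissible.
\end{lem}

\begin{proof}
Multiply $g$ by $e^{2\eps\phi}$, where $\partial_\nu\phi>0$ on each face and $\eps>0$ is small.
This makes the faces strictly convex and preserves (1).
Choose defining functions $\zeta_1,\zeta_2\le0$ for the faces.
After replacing $\zeta_i$ by $e^{A\zeta_i}-1$ with large $A$, each has positive definite Hessian near its face.
Let $\mu$ be a smooth convex function on $\RR^2$, nondecreasing in each variable, which approximates $\max$ from above and equals it outside a thin strip around the diagonal.
Then $\{\mu(\zeta_1,\zeta_2)\le0\}$ has smooth strictly convex boundary.
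\end{proof}

Let $(\Sigma,g_\Sigma)$ be a compact $d$-manifold, possibly with boundary, and let $h_\Sigma>0$ be a function on it.
We will use metrics of the form
\begin{equation}\label{eq:warped}
dr^2+f(r)^2d\sigma^2+\ell(r)^2g_\Sigma+v(r)^2h_\Sigma^2d\theta^2.
\end{equation}
Set $x_f=f'/f$, $x_\ell=\ell'/\ell$, $x_v=v'/v$ and $H=2x_f+d\,x_\ell+x_v$.
By the formulas for warped products \cite[Section 9.J]{Besse}, the Ricci tensor of \eqref{eq:warped} is a sum $D+E$.
The tensor $D$ is diagonal, and its values on unit vectors tangent to the four factors are
\begin{equation}\label{eq:D}
\begin{aligned}
D_r&=-2\frac{f''}{f}-d\,\frac{\ell''}{\ell}-\frac{v''}{v},
&\qquad D_\sigma&=\frac1{f^2}-x_f'-Hx_f,\\
D_\Sigma&=-x_\ell'-Hx_\ell,
& D_\theta&=-x_v'-Hx_v.
\end{aligned}
\end{equation}
The tensor $E$ consists of the terms containing $\Ric_\Sigma$ or derivatives of $h_\Sigma$.
It involves neither $f$ nor second derivatives of $\ell$ and $v$, and
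\begin{equation}\label{eq:E}
|E|\le C(g_\Sigma,h_\Sigma)\cdot\bigl(\ell^{-2}+\ell^{-1}|x_v-x_\ell|\bigr).
\end{equation}
If $v=\ell$, then $E$ is the Ricci tensor of $g_\Sigma+h_\Sigma^2d\theta^2$.
If $d=0$, then $E=0$, and everything concerning $\ell$ is to be ignored.

The next lemma is a one-variable version of Perelman's smoothing \cite{P}.

\begin{lem}\label{lem:smooth}
Suppose that $f,\ell,v$ are continuous, and that on each of the sets $r\le\tau$ and $r\ge\tau$ they are smooth and \eqref{eq:warped} has $\Ric>0$.
Suppose that $x_f$, $x_\ell$ and $x_v$ all jump strictly down at $\tau$.
Then $f,\ell,v$ can be smoothed in an arbitrarily small neighborhood of $\tau$ so that $\Ric>0$.
\end{lem}

\begin{proof}
On $[\tau-\eta,\tau+\eta]$ replace each of $\log f$, $\log\ell$, $\log v$ by the cubic polynomial with the same values and first derivatives at the ends.
As $\eta\to0$, these polynomials and their first derivatives stay bounded.
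Their second derivatives equal $J/(2\eta)+O(1)$, where $J<0$ is the corresponding jump.
So $\Ric>0$ on this interval, by \eqref{eq:D} and \eqref{eq:E}.
The new functions are $C^1$ and piecewise smooth.
Since $\Ric$ is affine in their second derivatives, a local mollification preserves its positivity.
\end{proof}

\begin{lem}\label{lem:neck}
For every $\lambda<1$ there are smooth positive functions $F,V$ on some interval $[0,T]$ such that the metric $dt^2+F^2d\sigma^2+V^2d\theta^2$ has $\Ric>0$ and
\[F'(0)=0,\qquad F'(T)>\lambda,\qquad V'(T)>0.\]
\end{lem}

\begin{proof}
The eigenvalues of the Ricci tensor are
\begin{equation}\label{eq:three}
-2\frac{F''}{F}-\frac{V''}{V},\qquad
-\frac{F''}{F}+\frac{1-F'^2}{F^2}-\frac{F'V'}{FV},\qquad
-\frac{V''}{V}-2\frac{F'V'}{FV}.
\end{equation}
Let $\rho''=1/(2\rho^2)$, $\rho(0)=1$ and $\rho'(0)=0$, so that $\rho'^2=1-1/\rho$ and $\rho'\to1$.
The Schwarzschild metric
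\[g_S=dt^2+\rho^2d\sigma^2+(2\rho')^2d\theta^2,\qquad t\ge0,\]
is a smooth Ricci-flat metric on $\Sp^2\times\RR^2$.
The function $\rho$ is smooth on this manifold, and its Hessian has eigenvalues $\rho''$ and $\rho'^2/\rho$, each twice.
Therefore, on any given compact set and for small $b>0$,
\[\Ric(e^{-2b\rho}g_S)=b\,(2\nabla^2\rho+\Delta\rho\cdot g_S)+O(b^2)>0.\]
Use the arc length of the new metric as a parameter, and call its warping functions $F$ and $V_0$.
Their derivatives are $\rho'(1-b\rho)$ and $2(\rho''-b\rho'^2)$.
Taking the compact set large and then $b$ small, we find $T$ such that $F'(0)=0$ and $F'(T)>\lambda$, while $\Ric>0$, $F'\ge0$ and $V_0'>0$ on $[0,T+1]$.

It remains to deal with $V_0(0)=0$.
Positivity of the last expression in \eqref{eq:three} shows that $V_0$ is concave, so $V_0'/V_0$ decreases.
The function $-V_0''/V_0$ is a sectional curvature, so it is continuous on $[0,T+1]$.
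Set $V(t)=V_0(t+\gamma)$ for small $\gamma>0$.
Passing from $V_0$ to $V$ does not increase the term $F'V'/(FV)$, and changes $V''/V$ by a uniformly small amount.
By compactness, the expressions \eqref{eq:three} for $V_0$ have a positive lower bound, so they stay positive.
\end{proof}

A submanifold $\Sigma\subset W$ is \emph{neat} if it is transverse to $\partial W$ and $\partial\Sigma=\Sigma\cap\partial W$.

\begin{techlem}\label{techlem}
Let $W$ be admissible, and let $\Sigma\subset W$ be a compact neat submanifold of codimension $3$ with trivial normal bundle.
Then the complement of an open tubular neighborhood of $\Sigma$, with its corner rounded, is admissible.
\end{techlem}

\begin{proof}
Let $m=\dim W$, and let $G=g+h^2d\theta^2$ be as in the definition.
After an isotopy, $\Sigma$ meets $\partial W$ orthogonally.
Then $\partial\Sigma$ is convex in $\Sigma$ for the induced metric $g_\Sigma$.
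Choose an orthonormal normal frame, and a tubular neighborhood $\Sigma\times B^3$ which is tangent to this frame and meets $\partial W$ in $\partial\Sigma\times B^3$.
Let $r$ be the radial coordinate in the small ball $B^3$, and set
\[h_\Sigma=h|_\Sigma,\qquad G_\Sigma=g_\Sigma+h_\Sigma^2d\theta^2,\qquad G_0=dr^2+r^2d\sigma^2+G_\Sigma.\]
Thus $G=G_0$ at $r=0$.
All tensors below are $\mathrm O(2)$-invariant, and convexity always refers to the induced metric on $W$.

\medskip
\noindent\textit{Step 1.}
We construct a metric on $(W\setminus\Sigma)\times\Sp^1$ with $\Ric>0$ and weakly convex boundary, which for small $r$ has the form \eqref{eq:warped} with
\begin{equation}\label{eq:cone}
f=\lambda r\,(1-2m\delta\sqrt r)^{1/2},\qquad \ell=v=(1-2\delta\sqrt r)^{1/2}
\end{equation}
for some $\delta>0$ and $0<\lambda<1$.

For a tensor $a$ consider the pointwise norm $\|a\|=|a|+r|\nabla a|+r^2|\nabla^2a|$, computed with respect to $G_0$.
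The Levi-Civita connections of $G_0+a$ and $G_0$ differ by a contraction of $(G_0+a)^{-1}$ with $\nabla a$.
Hence $r^2\bigl(\Ric(G_0+a)-\Ric(G_0)\bigr)$ is a universal smooth function of $(a,r\nabla a,r^2\nabla^2a)$.
Let $L$ be the linearization of $\Ric$ at $G_0$.
For $\|a\|,\|a'\|\le\frac14$, Taylor's formula gives
\begin{align}
|\Ric(G_0+a+a')-\Ric(G_0+a)|&\le Cr^{-2}\|a'\|,\label{eq:lip}\\
|\Ric(G_0+a+a')-\Ric(G_0+a)-La'|&\le Cr^{-2}\|a'\|\,(\|a\|+\|a'\|).\label{eq:taylor}
\end{align}

Consider the tensor
\[\kappa=-2\sqrt r\,(m\,r^2d\sigma^2+G_\Sigma),\qquad\|\kappa\|\le C\sqrt r.\]
The metric $G_0+\delta\kappa$ is given by \eqref{eq:cone} with $\lambda=1$.
Differentiating \eqref{eq:D} at $\delta=0$, we see that $r^{3/2}L\kappa$ is diagonal with eigenvalues
\[\tfrac32m-\tfrac14(m-2),\qquad \tfrac{15}4m+\tfrac12(m-2),\qquad\tfrac34\]
in the directions of $\partial_r$, $\Sp^2$ and $\Sigma\times\Sp^1$, respectively.
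So $L\kappa\ge\frac34r^{-3/2}G_0$.
This gain will absorb all errors, which are of order $r^{-1}$.

Fix a smooth function $\chi\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.
For small $r_1>0$ set
\[a=\bigl(1-\chi(r/r_1)\bigr)(G-G_0).\]
Then $\|a\|\le Cr$.
Here and in the rest of this step, the constants $C$ do not depend on $r_1$ or on $\delta\in(0,1]$.
By \eqref{eq:lip} and \eqref{eq:taylor}, there is $r_0>0$, also independent of $r_1$ and $\delta$, such that for $r\le r_0$
\begin{equation}\label{eq:gain}
\Ric(G_0+a+\delta\kappa)\ge\Ric(G_0+a)+\tfrac12\delta r^{-3/2}G_0,
\qquad |\Ric(G_0+a)|\le C/r.
\end{equation}

Next we estimate the boundary; this is not needed if $\partial\Sigma=\emptyset$.
Let $\zeta$ be minus the distance to $\partial\Sigma$ in $\Sigma$, viewed as a function on $\Sigma\times B^3$.
For any metric, let $B$ denote the restriction of the Hessian of $\zeta$ to the tangent spaces of $\partial W$.
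It is a positive multiple of the second fundamental form.
For every metric \eqref{eq:warped}, the form $B$ is the pullback of the second fundamental form of $\partial\Sigma$ in $(\Sigma,g_\Sigma)$.
In particular, all such metrics have weakly convex boundary, and $B(G_0+\delta\kappa)=B(G_0)$.
As before, $r\bigl(B(G_0+a)-B(G_0)\bigr)$ is a smooth function of $(a,r\nabla a)$.
Its first and second differences give
\begin{equation}\label{eq:B}
\begin{gathered}
|B(G_0+a)|\le C,\\
|B(G_0+a+\delta\kappa)-B(G_0+a)|\le Cr^{-1}\|a\|\,\|\delta\kappa\|\le C\delta\sqrt r.
\end{gathered}
\end{equation}

Now choose $\delta$ so small that $G+\delta\chi(r/r_0)\kappa$ has $\Ric>0$ and strictly convex boundary away from $\Sigma$.
For $r\le r_0/2$ this is possible by \eqref{eq:gain} and \eqref{eq:B}, which also hold for $a=G-G_0$.
Elsewhere it is possible by compactness.
Let $4r_1<r_0$, and consider
\[G'=G+\delta\chi(r/r_0)\kappa-\chi(r/r_1)(G-G_0).\]
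This metric agrees with the previous one for $r\ge r_1$, and with $G_0+\delta\kappa$ for $r\le r_1/2$.
Its boundary can fail to be weakly convex only where $r_1/2\le r\le r_1$, and there $|B(G')|\le C$.

To restore convexity, fix a smooth function $\xi\ge0$ supported in $[\frac14,2]$ and equal to $1$ on $[\frac12,1]$.
Set
\[G''=e^{2\phi}G',\qquad \phi=A\,\zeta\,\chi(-\zeta/r_1)\,\xi(r/r_1).\]
Then $B(G'')=B(G')+A\,\xi(r/r_1)\,|d\zeta|_{G'}^2\,G'$.
So $B(G'')\ge0$ for a large constant $A$ independent of $r_1$.
Since $\|\phi\|\le Cr$, the estimates \eqref{eq:lip} and \eqref{eq:gain} give
\[\Ric(G'')\ge\bigl(\tfrac12\delta r^{-3/2}-Cr^{-1}\bigr)G_0\qquad\text{for } r\le2r_1.\]
Hence $\Ric(G'')>0$ everywhere if $r_1$ is small.
For $r\le r_1/4$ we have $G''=G_0+\delta\kappa$.

Finally, in the latter region multiply $f$ by $1-(1-\lambda)\chi(4r/r_1)$, where $\lambda<1$ is close to $1$.
For $r\le r_1/8$ this only increases the term $1/f^2$ in \eqref{eq:D}.
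For $r_1/8\le r\le r_1/4$ it is a small perturbation on a compact set.
This completes Step~1.

\medskip
\noindent\textit{Step 2.}
We cut at $r=\tau$ for small $\tau>0$ and attach a neck.
All choices made in Step~1 are now fixed.

Apply Lemma~\ref{lem:neck} to $\lambda$, and define $u\colon[0,T]\to\RR$ by
\[(F^2Vu')'=-F^2V,\qquad u'(0)=0,\qquad u(T)=0.\]
Set $\eps=f(\tau)/F(T)$; it is comparable to $\tau$.
Keep the metric on $r\ge\tau$.
For $r=\tau+\eps(t-T)$ with $t\in[0,T]$, use \eqref{eq:warped} with
\[f=\eps F(t),\qquad \ell=\ell(\tau)\exp\bigl(\eps^{3/4}u(t)\bigr),\qquad v=v(\tau)\,\frac{V(t)}{V(T)}.\]
Let $c>0$ be a lower bound for the expressions \eqref{eq:three}.
By \eqref{eq:D} and \eqref{eq:E}, on the neck we have
\begin{gather*}
D_r,\ D_\sigma,\ D_\theta\ge\eps^{-2}\bigl(c-O(\eps^{3/4})\bigr),\\
D_\Sigma=\eps^{-2}\bigl(\eps^{3/4}-O(\eps^{3/2})\bigr),\qquad |E|=O(\eps^{-1}).
\end{gather*}
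So the neck has $\Ric>0$ if $\tau$ is small.

Let us check the jumps at $r=\tau$.
On the side of the neck,
\[f'=F'(T)>\lambda,\qquad x_v>0,\qquad x_\ell=O(\tau^{-1/4}).\]
On the other side, \eqref{eq:cone} gives
\[f'<\lambda,\qquad x_v=x_\ell\le-\tfrac12\delta\tau^{-1/2}.\]
For small $\tau$ all three jumps are downward, and Lemma~\ref{lem:smooth} applies.

The resulting manifold is diffeomorphic to the complement of a tubular neighborhood of $\Sigma$.
Its new face $t=0$ is totally geodesic, since $f'=\ell'=0$ there.
The old face is weakly convex, since we have changed the metric only within the class \eqref{eq:warped}.
The two faces are orthogonal, and Lemma~\ref{lem:corners} finishes the proof.
\end{proof}

\subsection{Three claims}
These claims provide the first floor of the tower, the further floors, and the closed manifold.

\begin{claim}\label{claim:start}
For every $k\ge1$, the lens space $\Sp^3/\ZZ_k$ with an open ball removed is admissible.
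\end{claim}

\begin{proof}
Take the round metric, and let $r$ be the distance to a point.
Fix a small $\tau>0$ and remove the ball $r<\tau$.
Choose a smooth function $\mu(r)$ such that $\mu'<0$ on $[\tau,2\tau)$ and $\mu=0$ for $r\ge2\tau$.
Let $h=v(r)$, where $v=1$ for $r\ge2\tau$ and $v'=b\mu/\sin^2r$.
Then $\Delta h\le0$, with strict inequality near $r=\tau$.
For small $b>0$ we also have $\Ric_g-h^{-1}\nabla^2h>0$.

Apply Lemma~\ref{lem:neck} with $\lambda=\cos\tau$.
Rescale this neck and its function $V$ to match at $r=\tau$, and attach it.
For small $b$ both $x_f$ and $x_v$ jump down, so we can use Lemma~\ref{lem:smooth} with $d=0$.
The new boundary is totally geodesic.
It remains to add to $h$ a small positive multiple of a function with Laplacian $-1$, and to apply Lemma~\ref{lem:corners}.
\end{proof}

The next claim adapts an argument for closed manifolds from \cite{BB,GPT}.

\begin{claim}\label{claim:bundle}
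Let $P\to W$ be a principal circle bundle with nonzero real Euler class.
If $W$ is admissible, then so is $P$.
\end{claim}

\begin{proof}
Pull the bundle back to $(W\times\Sp^1,G)$.
By Hodge theory for manifolds with boundary, the cohomology class of its curvature contains a unique form $\omega$ such that $d^*\omega=0$, and $\iota_\nu\omega=0$ on the boundary.
By uniqueness, $\omega$ is $\mathrm O(2)$-invariant, so it comes from $W$.
Let $\alpha$ be a connection form on $P$ with $d\alpha=\omega$.

Write $|\omega|^2=\sum_{i<j}\omega_{ij}^2$.
Since $\omega\ne0$, there is a constant $c>0$ for which the Neumann problem
\[\Delta_G\phi=\tfrac12|\omega|^2-c,\qquad\partial_\nu\phi=c\]
has a solution.
It does not depend on $\theta$.
Set $w=\eps\exp(\eps^2\phi)$ and consider the metric $(g+w^2\alpha^2)+h^2d\theta^2$ on $P\times\Sp^1$.
Let $U$ be the unit vector along the fiber of $P$, and let $X$ be a horizontal unit vector.
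O'Neill's formulas \cite[Chapter 9]{Besse} give
\begin{align*}
\Ric(U,U)&=\tfrac12w^2|\omega|^2-w^{-1}\Delta_Gw=c\,\eps^2+O(\eps^4),\\
|\Ric(U,X)|&=\tfrac12w^{-2}\,|d^*(w^3\omega)(X)|=O(\eps^3),\\
\Ric(X,X)&=\Ric_G(X,X)+O(\eps^2).
\end{align*}
So $\Ric>0$ for small $\eps$.

The second fundamental form of $\partial P$ equals that of $\partial W$ on horizontal vectors.
Its value on $U$ is $\partial_\nu w/w=c\,\eps^2$.
The mixed terms are $\pm\frac12w\,\omega(\nu,X)=0$.
Thus $\partial P$ is strictly convex.
\end{proof}

For the third claim we need the following result of Perelman \cite[Section 4]{P}; a detailed proof is given in \cite{BWW}.

\begin{thm}[Perelman's Gluing Theorem]\label{thm:glue}
Suppose that two compact manifolds with $\Ric>0$ are glued along an isometry of their boundaries, and the sum of the two second fundamental forms is positive definite.
Then the glued manifold has a smooth metric with $\Ric>0$.
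\end{thm}

\begin{claim}\label{claim:cap}
If $W$ is admissible, then the closed manifold
\[M=(W\times\Sp^1)\cup(\partial W\times\DD)\]
has a metric with $\Ric>0$.
Moreover, $\pi_1M\cong\pi_1W$.
\end{claim}

\begin{proof}
Since $\partial W\ne\emptyset$, the second statement follows from van Kampen's theorem.

On $W\times\Sp^1$ use the metric $g+\eps^2h^2d\theta^2$.
It has $\Ric>0$, and the principal curvatures of its boundary do not depend on $\eps$.
They are positive along $\partial W$.
On $\partial W\times\DD$ use $e^{2\phi}\bar g$, where
\[\bar g=g|_{\partial W}+\eps^2h^2|dz|^2,\qquad\phi=\eps^{3/2}(1-|z|^2).\]
The boundary metrics agree.
The Ricci curvature of $\bar g$ is bounded independently of $\eps$.
With respect to $\bar g$ we have
\[|d\phi|=O(\sqrt\eps),\qquad\nabla^2\phi\le O(\sqrt\eps)\,\bar g,\qquad\Delta\phi=-4\eps^{-1/2}h^{-2}.\]
For $n=\dim M$ and small $\eps$, it follows that
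\[\Ric(e^{2\phi}\bar g)=\Ric(\bar g)-(n-2)(\nabla^2\phi-d\phi^2)-\bigl(\Delta\phi+(n-2)|d\phi|^2\bigr)\bar g>0.\]
The principal curvatures of the boundary of this piece are $O(\sqrt\eps)$ along $\partial W$, and $(\eps h)^{-1}+O(\sqrt\eps)$ along $\Sp^1$.
Hence Theorem~\ref{thm:glue} applies for small $\eps$.
\end{proof}

\subsection{Loose manifolds}

\begin{defn}
A compact connected manifold $W$ is \emph{loose} if there is a map $\psi\colon W\to K$ to a finite connected $2$-dimensional complex such that
\begin{enumerate}
\item $\psi$ induces an isomorphism of fundamental groups;
\item there are $c\in H^2(K;\ZZ)$ and $S\in\pi_2W$ with $c(\psi_*S)=1$.
\end{enumerate}
\end{defn}

This property contrasts with reliability.
Since $H_2(K;\ZZ)$ is torsion-free, a torus in a loose manifold which is nonzero in $H_2(\pi_1W;\ZZ)$ has no finite cover that bounds.

\begin{claim}\label{claim:drill}
Let $P$ be an admissible manifold of dimension at least $3$.
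Suppose that some map $\psi\colon P\to Z$ to a finite connected $3$-dimensional complex induces an isomorphism of fundamental groups.
Then there is a loose admissible manifold $W$ with the same dimension and the same fundamental group as $P$.
\end{claim}

\begin{proof}
Fix an open $3$-cell $\Omega\subset Z$.
After a homotopy, $\psi$ maps a small ball in $P$ to $\Omega$ by a submersion, and it is smooth over a ball in each open $3$-cell.
By Sard's theorem, we can choose a finite set $A\subset Z$ of regular values of both $\psi$ and $\psi|_{\partial P}$ with the following properties.
It consists of two points $a,b\in\Omega$ and one point in every other open $3$-cell, and $\psi^{-1}(a)\ne\emptyset$.

Then $\Sigma=\psi^{-1}(A)$ is a compact neat submanifold of codimension $3$ with trivial normal bundle.
By Technical Lemma~\ref{techlem}, the complement $W$ of its tubular neighborhood is admissible.
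By general position, $W$ is connected, and the inclusions $W\subset P$ and $Z\setminus A\subset Z$ induce isomorphisms of fundamental groups.
The space $Z\setminus A$ retracts by deformation onto the union of the $2$-skeleton and a disc in $\Omega$ that separates $a$ from $b$.
So it is homotopy equivalent to a finite $2$-dimensional complex $K$, and we get (1).

Collapsing $Z\setminus\Omega$ to a point gives a map
\[Z\setminus A\to\Sp^3\setminus\{a,b\}\simeq\Sp^2.\]
Its composition with $\psi$ has degree $\pm1$ on a normal sphere of $\psi^{-1}(a)$.
This gives (2).
\end{proof}

\begin{claim}\label{claim:extend}
Let $W$ be loose and admissible, and let
\[1\to\ZZ_k\to\Gamma\to\pi_1W\to1\]
be a central extension, where $k\ge1$.
Then there is a principal circle bundle $P\to W$ such that $P$ is admissible and $\pi_1P\cong\Gamma$.
Moreover, some map from $P$ to a finite connected $3$-dimensional complex induces an isomorphism of fundamental groups.
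\end{claim}

\begin{proof}
Let $\psi$, $K$, $c$ and $S$ be as in the definition, and set $\pi=\pi_1W=\pi_1K$.
Let $\bar e\in H^2(\pi;\ZZ_k)$ be the class of the extension.
Since $H^3(K;\ZZ)=0$, the pullback of $\bar e$ to $K$ lifts to a class $e\in H^2(K;\ZZ)$.
This pullback vanishes on spheres, so $e(\pi_2K)\subset k\ZZ$.
Adding to $e$ a multiple of $k\,c$, we achieve $e(\psi_*S)=k$.
Thus
\begin{equation}\label{eq:spheres}
e(\pi_2K)=e(\psi_*\pi_2W)=k\ZZ.
\end{equation}

Let $Z\to K$ be the circle bundle with Euler class $e$, and let $P\to W$ be its pullback.
The space $Z$ has the homotopy type of a finite $3$-dimensional complex.
By \eqref{eq:spheres}, the real Euler class of $P$ is nonzero, so $P$ is admissible by Claim~\ref{claim:bundle}.

The homotopy fiber of $e\colon K\to K(\ZZ,2)$ is $Z$, and the homotopy fiber of $\bar e\colon K(\pi,1)\to K(\ZZ_k,2)$ is $K(\Gamma,1)$.
Therefore reduction modulo $k$ gives maps of fibrations
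\[P\to Z\to K(\Gamma,1)\qquad\text{over}\qquad W\to K\to K(\pi,1).\]
On the fundamental groups of the fibers they induce $\ZZ=\ZZ\to\ZZ_k$.
By \eqref{eq:spheres}, the fiber generates a subgroup of order exactly $k$ in both $\pi_1P$ and $\pi_1Z$.
It follows that $\pi_1P\to\pi_1Z\to\Gamma$ are isomorphisms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $s=n-3$.
Write the given group $N$ as the last term of a sequence of central extensions with finite cyclic, possibly trivial, kernels
\[1=\Gamma_0\leftarrow\Gamma_1\leftarrow\dots\leftarrow\Gamma_s=N.\]
For $1\le i\le s$ we construct an admissible manifold $P_i$ of dimension $i+2$ with $\pi_1P_i\cong\Gamma_i$, together with a map to a finite connected $3$-dimensional complex that induces an isomorphism of fundamental groups.

Claim~\ref{claim:start} provides $P_1$, which is itself such a complex.
To obtain $P_{i+1}$ from $P_i$, apply Claim~\ref{claim:drill} and then Claim~\ref{claim:extend}.
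Finally, Claim~\ref{claim:cap} turns $P_s$ into a closed manifold of dimension $s+3=n$ with positive Ricci curvature and fundamental group $N$.
\end{proof}

\small
\begin{thebibliography}{BWW19}

\bibitem[And90]{A}
M.~T. Anderson,
\emph{Short geodesics and gravitational instantons},
J. Differential Geom. \textbf{31} (1990), 265--275.

\bibitem[BB78]{BB}
L.~B\'erard-Bergery,
\emph{Certains fibr\'es \`a courbure de Ricci positive},
C. R. Acad. Sci. Paris S\'er. A \textbf{286} (1978), 929--931.

\bibitem[Bes87]{Besse}
A.~L. Besse,
\emph{Einstein manifolds},
Springer, 1987.

\bibitem[BNS24]{BNS}
E.~Bru\`e, A.~Naber and D.~Semola,
\emph{Compact manifolds with unbounded nilpotent fundamental groups and positive Ricci curvature},
preprint, 2024.

\bibitem[BWW19]{BWW}
B.~Botvinnik, M.~G. Walsh and D.~J. Wraith,
\emph{Homotopy groups of the observer moduli space of Ricci positive metrics},
Geom. Topol. \textbf{23} (2019), 3003--3040.

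\bibitem[Dek96]{D}
K.~Dekimpe,
\emph{Almost-Bieberbach groups: affine and polynomial structures},
Lecture Notes in Math. 1639, Springer, 1996.

\bibitem[FY92]{FY}
K.~Fukaya and T.~Yamaguchi,
\emph{The fundamental groups of almost nonnegatively curved manifolds},
Ann. of Math. (2) \textbf{136} (1992), 253--333.

\bibitem[GPT98]{GPT}
P.~B. Gilkey, J.~Park and W.~Tuschmann,
\emph{Invariant metrics of positive Ricci curvature on principal bundles},
Math. Z. \textbf{227} (1998), 455--463.

\bibitem[KPT18]{KPT}
V.~Kapovitch, A.~Petrunin and W.~Tuschmann,
\emph{On the torsion in the center conjecture},
Electron. Res. Announc. Math. Sci. \textbf{25} (2018), 27--35.

\bibitem[KW11]{KW}
V.~Kapovitch and B.~Wilking,
\emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below},
arXiv:1105.5955.

\bibitem[Per97]{P}
G.~Perelman,
\emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers},
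in: Comparison geometry, MSRI Publ. 30, Cambridge Univ. Press, 1997, 157--163.

\bibitem[RT24]{RT}
P.~Reiser and F.~Tripaldi,
\emph{Surgery and positive Bakry--\'Emery Ricci curvature},
preprint, 2024.

\bibitem[SY91]{SY}
J.-P. Sha and D.~Yang,
\emph{Positive Ricci curvature on the connected sums of $S^n\times S^m$},
J. Differential Geom. \textbf{33} (1991), 127--137.

\bibitem[Wil00]{W}
B.~Wilking,
\emph{On fundamental groups of manifolds of nonnegative curvature},
Differential Geom. Appl. \textbf{13} (2000), 129--165.

\end{thebibliography}

\end{document}
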